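\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\date{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.2cm}

\centerline{{\Large\bf The weak-coupling limit to the Landau equation}}

\vskip .1in

\centerline{{\Large\bf for Newtonian particles with vanishing noise}}

\vskip 0.3in

{\small
\noindent
{\bf Abstract.}
We derive the nonlinear, spatially inhomogeneous Landau equation with the Coulomb
kernel from $N=\eps^{-3}$ Newtonian particles interacting through a potential
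$\sqrt{\eps}\,\phi(x/\eps)$. The positions are perturbed by a Cauchy noise whose
intensity may vanish like a small power of $\eps$, and no trace of the noise remains
in the limit. The convergence is quantitative and holds as long as the solution of the
Landau equation is smooth. We assume neither closeness to equilibrium nor a sign of
the potential. The problem without noise remains open.
}

\vskip 0.2in

\noindent
{\bf Mathematics Subject Classification} \ 82C40, 60K35, 35Q84, 82C22

\noindent
Running head: The weak-coupling limit

\section*{Introduction}

The subject of this paper is the passage from Newton's law to the Landau equation
$$
\partial_tf+v\cdot\nabla_xf=
{\rm div}_v\int_{\R^3} a(v-w)\bigl[f(w)\nabla_v f(v)-f(v)\nabla_w f(w)\bigr]\,dw,
\quad
a(w)=\frac{\kappa}{8\pi|w|}\Bigl(I-\frac{w\otimes w}{|w|^2}\Bigr).
$$
This equation is expected to describe $N=\eps^{-3}$ particles in a unit box with the
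pair potential $\sqrt{\eps}\,\phi(x/\eps)$, see \cite{Sp} and \cite{BPS}.
In this weak-coupling scaling the gas is dense. A typical particle is always
interacting, and the collision operator results from $\eps^{-1}$ deflections of size
$\sqrt{\eps}$. No analog of Lanford's theorem is known here, even for short times.

The closest results are the following. Bobylev, Pulvirenti and Saffirio \cite{BPS}
proved consistency at the first order in time. Vel\'azquez and Winter \cite{VW},
\cite{W} obtained the equation, for short times, from a hierarchy truncated at the
level of two particles. Linear Landau equations have been derived for a particle in a
random potential (\cite{KP}, \cite{DGL}) and in a free gas \cite{BL}, and the
linearized equation has been derived in a dilute regime \cite{LB}. For the related
Lenard--Balescu problem see \cite{DS}. The spatially homogeneous equation is also the
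limit of Kac-type diffusions in the velocity space (\cite{FW}, \cite{Tab}), but there
the matrix $a$ is built into the model. We know of no derivation of the nonlinear
equation from the forces in the weak-coupling scaling, with or without noise.

We give such a derivation in the presence of a vanishing noise, in the spirit of the
derivation of the Euler equations by Olla, Varadhan and Yau \cite{OVY}
(see \cite{Rez} for a stochastic model leading to the Boltzmann equation).
The velocities obey Newton's law exactly. Each position is perturbed by a Cauchy
process multiplied by a number $\nu$, which may tend to zero at any speed subject to
$\nu\ge\eps^\delta$. Here $\delta>0$ is a small absolute constant. The noise has the
same small intensity in microscopic and macroscopic units. It contributes nothing to
the limit, but it is essential in the proof, where it destroys correlations.

Section~1 describes the model and contains two auxiliary lemmas. In Section~2 we state
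the result (Theorem~\ref{main}) and introduce a stopping time. Section~3 shows that up
to this time the empirical measure is an approximate solution of a regularized Landau
equation. In Section~4 we prove stability of such solutions and complete the proof.

The argument is based on the {\it approximative Holmgren method}, which Bogachev,
Da~Prato, R\"ockner and Shaposhnikov \cite{BDRS} devised to prove uniqueness for
infinite-dimensional Fokker--Planck--Kolmogorov equations. A solution is tested against
a function that solves the adjoint equation only approximately. The defect is then
estimated through the identity for the square of the test function, or through
derivative bounds that need no ellipticity. We apply this to equations of growing
dimension, on three scales. On the scale of one encounter the test function contains a
corrector, and the identity for its square controls the velocities (Lemma~\ref{vel}).
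On intermediate scales we use the adjoint equation with frozen velocities, whose defect
is only logarithmic for the Cauchy noise (Lemma~\ref{harn}). On the macroscopic scale
we use a degenerate adjoint equation (Section~4). Correctors of this kind are classical
\cite{PSV}, and freezing coefficients on a short interval to obtain densities is an idea
of \cite{FP} and \cite{DR}. A derivation needs, in addition, bounds on the density down
to the range of the potential and a stability estimate for the local, quadratic
collision term. We obtain the two together, by a continuity argument.

\section{Framework and preliminaries}

Let $\T=\R^3/\mathbb{Z}^3$. Points of $\T\times\R^3$ are denoted by $z=(x,v)$.
Fix a radial function $\phi\in C_0^\infty(\R^3)$ supported in the unit ball and set
$$
\kappa=\int_0^\infty \varrho^3\,\widehat\phi(\varrho)^2\,d\varrho,
\qquad \widehat\phi(|k|)=\int_{\R^3} e^{-ik\cdot x}\phi(x)\,dx .
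$$
For large $N$ put $\eps=N^{-1/3}$, $\phi_\eps(x)=\phi(x/\eps)$ and
$F=-\sqrt{\eps}\,\nabla\phi_\eps$, regarded as a function on $\T$.
Let $W_1,\ldots,W_N$ be independent Cauchy processes in $\R^3$, that is, L\'evy
processes with $\E e^{ik\cdot W_i(t)}=e^{-t|k|}$. Their generator is $-|\nabla|$ and
their L\'evy measure is $\pi^{-2}|y|^{-4}dy$. For $0<\nu\le1$ we consider the system
\begin{equation}\label{sys}
dX_i=V_i\,dt+\nu\,dW_i,\qquad dV_i=F_i\,dt,\qquad F_i=\sum_{j\ne i}F(X_i-X_j).
\end{equation}
The force is smooth, so there is a unique global solution. Its law solves the
Fokker--Planck--Kolmogorov equation with the operator
$$
\mathcal{L}=\sum_{i=1}^N\bigl(L_0^{(i)}+F_i\cdot\nabla_{v_i}\bigr),
\qquad L_0=v\cdot\nabla_x-\nu|\nabla_x|,
$$
where $L_0^{(i)}$ acts on the $i$th particle. We write $Z_i=(X_i,V_i)$,
$X_{ij}=X_i-X_j$, $V_{ij}=V_i-V_j$, and
$$
\mu_t=\frac1N\sum_i\delta_{Z_i(t)},\qquad \rho_t=\frac1N\sum_i\delta_{X_i(t)} .
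$$

Let $\langle v\rangle=(1+|v|^2)^{1/2}$. With derivatives taken in all variables, set
$$
\|u\|_{n,m}=\max_{|\alpha|\le n}\|\langle v\rangle^m\partial^\alpha u\|_{L^\infty},
\quad \|u\|_n=\|u\|_{n,0},\quad
\|\mu\|_{-n}=\sup\{\langle\mu,u\rangle\colon\ u\in C_b^\infty,\ \|u\|_n\le1\}.
$$
In particular, $\|\cdot\|_{-1}$ is the bounded Lipschitz norm.

Let $p_r(x)=\pi^{-2}r(r^2+|x|^2)^{-2}$ be the Poisson kernel on $\R^3$ and let $P_r$ be
its periodization. Convolution with $P_r$ in $x$ is denoted by $P_r\mu$. We have
$P_r*P_{r'}=P_{r+r'}$, $\partial_rP_r=-|\nabla|P_r$, and
\begin{equation}\label{poi}
\begin{gathered}
|\nabla P_r|\le 2r^{-1}P_r,\quad |\partial_rP_r|\le 3r^{-1}P_r,\quad
|\partial^\alpha P_r|\le C_\alpha r^{-|\alpha|}e^{-r}P_r\ \ (|\alpha|\ge1),\\
P_r(x+y)\le C(1+|y|/r)^4P_r(x),\quad
\int_{\R^3}\min(1,|y|)\,p_r(y)\,dy\le Cr\log(2/r)\ \ (r\le1).
\end{gathered}
\end{equation}

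The matrix $a$ from the Introduction equals $\frac{\kappa}{8\pi}\nabla^2|w|$, so its
Fourier transform is $\kappa\,\xi\otimes\xi\,|\xi|^{-4}$. Put $a_\nu=p_{2\nu}*a$. This
matrix is nonnegative and $|\partial^\beta a_\nu|\le C_\beta\nu^{-1-|\beta|}$.
With convolutions in $v$, define
$$
Q_\nu(g,h)=(a_\nu*g):\nabla_v^2h+\kappa(p_{2\nu}*g)h,
\qquad
D_g\varphi=(a_\nu*g):\nabla_v^2\varphi+2({\rm div}\,a_\nu*g)\cdot\nabla_v\varphi .
$$
Then $\langle Q_\nu(g,h),\varphi\rangle=\langle h,D_g\varphi\rangle$, which defines
$Q_\nu$ also for measures. For $\nu=0$ we obtain the Landau operator $Q=Q_0$.
Since $|a|\le C|w|^{-1}$ and $|\nabla a|\le C|w|^{-2}$, uniformly in $\nu$ we have
\begin{equation}\label{conv}
\|a_\nu*g\|_n+\|\nabla a_\nu*g\|_n+\|p_{2\nu}*g\|_n\le C\|g\|_{n,4}.
\end{equation}

The first lemma is a version of Oleinik's estimate
(cf.\ \cite[Theorem~3.2.4]{SV} and \cite[Lemma~2.8]{BDRS}).

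\begin{lemma}\label{ole}
Let $n\ge4$, $m\ge0$, $0\le\nu\le1$. Let $A,b,c,h$ be continuous on
$[0,T]\times\T\times\R^3$, where $A$ is a symmetric nonnegative matrix,
$\|A(t)\|_n+\|b(t)\|_n+\|c(t)\|_n\le M$, and $\|h(t)\|_{n,m}$ is bounded.
If $\|u_0\|_{n,m}<\infty$, then the problem
$$
\partial_tu=\pm v\cdot\nabla_xu-\nu|\nabla_x|u+A:\nabla_v^2u+b\cdot\nabla_vu+cu+h,
\quad u(0)=u_0,
$$
has a unique bounded classical solution. It is nonnegative if $u_0,h\ge0$, and
$$
\|u(t)\|_{n,m}\le C(n,m,M,T)\Bigl(\|u_0\|_{n,m}+\int_0^t\|h(t')\|_{n,m}\,dt'\Bigr).
$$
\end{lemma}
\begin{proof}
The function $\langle v\rangle^mu$ solves an equation of the same type, so let $m=0$.
Uniqueness and positivity follow from the maximum principle. Suppose first that the data
are smooth with bounded derivatives and $A$ is uniformly positive. Then the
Feynman--Kac formula gives a solution with bounded spatial derivatives of all orders.
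Set $w=\sum_{|\alpha|\le n}|\partial^\alpha u|^2$. When the equation is differentiated,
the only commutators of order greater than $n$ are the terms $\partial A:S$ with
$S=\nabla_v^2\partial^\beta u$, $|\beta|=n-1$. Oleinik's inequality
\cite[Lemma~3.2.3]{SV} states that
$(\partial A:S)^2\le C\|A\|_2\,{\rm tr}(SAS)$ for every symmetric $S$.
Hence these terms are absorbed by
$2\sum_\alpha A\nabla_v\partial^\alpha u\cdot\nabla_v\partial^\alpha u$.
Also $-2\psi|\nabla|\psi\le-|\nabla|\psi^2$. Therefore,
$$
\partial_tw\le\pm v\cdot\nabla_xw-\nu|\nabla_x|w+A:\nabla_v^2w+b\cdot\nabla_vw
+Cw+C\sqrt{w}\,\|h\|_n ,
$$
and the maximum principle gives the estimate. It does not involve the ellipticity
constant, so the general case follows by approximation and compactness.
\end{proof}

We shall use the corrector $\chi$ and the majorant $G$ given by
$$
\chi(x,w)=\int_0^\infty(P_{2\nu t}*F)(x+tw)\,dt,
\qquad
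G(x)=\int_\eps^\infty r^{-1}e^{-r}P_r(x)\,dr .
$$
Note that $G\le CN$ and $\int_\T G\le C\log(1/\eps)$, and that
$G*\rho\le C\log(1/\eps)\|P_\eps\rho\|_{L^\infty}$ for every measure $\rho\ge0$.

\begin{lemma}\label{cor}
We have $(w\cdot\nabla_x-2\nu|\nabla_x|)\chi=-F$. There is an absolute constant $c$ such
that for $R\ge1/\nu$, $|w|\le2R$, $|\alpha|\le1$ and $|\beta|\le2$
\begin{equation}\label{chi}
|\partial_x^\alpha F|\le C\eps^{-1/2-|\alpha|}\,G/N,
\qquad
|\partial_x^\alpha\partial_w^\beta\chi|\le CR^c\eps^{1/2-|\alpha|}\,G/N .
\end{equation}
Moreover, for $|\beta|\le1$,
\begin{equation}\label{GK}
\Bigl|\partial_w^\beta\Bigl(N\int_\T F(x)\otimes\chi(x,w)\,dx-a_\nu(w)\Bigr)\Bigr|
\le CR^c\eps .
\end{equation}
\end{lemma}
\begin{proof}
Applied to the integrand of $\chi$, the operator $w\cdot\nabla_x-2\nu|\nabla_x|$ acts
as $d/dt$. This gives the first assertion. The bound for $F$ holds because $G\ge N/C$
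for $|x|\le\eps$. The derivatives of $\phi$, evaluated at $x/\eps$, are bounded by
$C\eps^3P_\eps(x)$. We put the derivatives on $\phi_\eps$ if $r'\le\eps$ and on $P_{r'}$
otherwise, and obtain
\begin{equation}\label{PF}
|\partial^\gamma P_{r'}*F|\le C_\gamma\,\eps^{7/2}r^{-1-|\gamma|}e^{-r}P_r,
\qquad r=\eps+r'.
\end{equation}
Take $r'=2\nu t$. Each $w$-derivative acts as $t\nabla$, where $t\le Rr$, and by
(\ref{poi}) the shift by $tw$ costs a factor $CR^8$. Integration in $t$ gives
(\ref{chi}).

Unfolding the periodization, we find
$$
N\int_\T F\otimes\chi\,dx=-N\eps\int_0^\infty\sum_{n\in\mathbb{Z}^3}
\nabla^2(p_{2\nu t}*\phi_\eps*\phi_\eps)(n+tw)\,dt .
$$
After rescaling, the term with $n=0$ equals
$$
\frac1{(2\pi)^3}\int_0^\infty\!\!\int_{\R^3}k\otimes k\,\widehat\phi(|k|)^2
e^{-2\nu t|k|+itk\cdot w}\,dk\,dt
=\frac{\kappa}{(2\pi)^3}\int_{\R^3}\frac{\xi\otimes\xi}{|\xi|^4}
e^{-2\nu|\xi|+i\xi\cdot w}\,d\xi=a_\nu(w),
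$$
where we used polar coordinates and $\xi=tk$. For the other terms note that
$N\eps\|\phi_\eps*\phi_\eps\|_{L^1}\le C\eps^4$. Let $|y|\le2\eps$ and $|\beta|\le1$.
The sum $\sum_{n\ne0}t^{|\beta|}|\nabla^{2+|\beta|}p_{2\nu t}(n+tw+y)|$ is at most $C$
for $t\le1/(8R)$ and at most $CR^ct^{-2}$ for larger $t$. This proves (\ref{GK}).
\end{proof}

\section{Convergence to the Landau equation}

Fix $T>0$. Our assumptions are the following.

\, (A) \, The function $f\ge0$ is a classical solution of
$\partial_tf+v\cdot\nabla_xf=Q(f,f)$ on $[0,T]\times\T\times\R^3$, the function
$f_0=f(0)$ is a probability density, and $\sup_{t\le T}\|f(t)\|_{n,m}<\infty$ for all
$n$ and $m$.

\, (B) \, The points $Z_i(0)$ are independent, have density $f_0$, and are independent
of the noise.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ with the following property. If {\rm(A)} and
{\rm(B)} hold, then there exist $\nu_0>0$, $C$ and $C_q$, $q\ge1$, depending only on
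$\phi$, $f$ and $T$, such that for $\eps^\delta\le\nu\le\nu_0$ the solution of
{\rm(\ref{sys})} satisfies
$$
\mathbb{P}\Bigl(\sup_{t\le T}\|\mu_t-f(t)\|_{-1}>C\nu\Bigr)\le C_qN^{-q}
\quad\hbox{for all } q\ge1 .
$$
\end{theorem}

\begin{remark}\rm
Let $\nu=\nu_N\to0$ with $\nu_N\ge N^{-\delta/3}$. The particles are exchangeable, so
for all $k$ and $t\le T$ the law of $(Z_1(t),\ldots,Z_k(t))$ converges weakly to
$f(t)^{\otimes k}$. Thus chaos propagates.
\end{remark}

\begin{example}\rm
(i) By the theorem of Guillen and Silvestre \cite{GS}, spatially homogeneous data
bounded by a Maxwellian have global solutions, which belong to the Schwartz class at
positive times. Started from any positive time, these solutions satisfy (A) for every
$T$. They need not be close to equilibrium.

(ii) Smooth inhomogeneous solutions are constructed in \cite{HST} for large data and
short times, and in \cite{Guo} near a Maxwellian for all times.
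\end{example}

We compare the particles with a solution of the regularized equation.

\begin{lemma}\label{reg}
For all $n\ge6$, $m\ge4$ there exist $\nu_0$ and $C$ such that for $\nu\le\nu_0$ the
problem
$$
\partial_tg=L_0^*g+Q_\nu(g,g),\quad g(0)=f_0,
$$
has a solution $g\ge0$ on $[0,T]$ with $\sup_t\|g(t)-f(t)\|_{n,m}\le C\nu$.
\end{lemma}
\begin{proof}
Let $g_0=f$ and let $g_{i+1}\ge0$ solve
$\partial_tg_{i+1}=L_0^*g_{i+1}+Q_\nu(g_i,g_{i+1})$ with initial value $f_0$.
The differences $h_i=g_i-f$ satisfy
$$
\partial_th_{i+1}=L_0^*h_{i+1}+Q_\nu(g_i,h_{i+1})+Q_\nu(h_i,f)+r,
\quad r=Q_\nu(f,f)-Q(f,f)-\nu|\nabla_x|f .
$$
Since $\|p_{2\nu}*u-u\|_n\le C\nu\|u\|_{n+2}$, we have $\|r\|_{n,m}\le C\nu$. As long as
$\|h_i\|_{n,m}\le1$, Lemma~\ref{ole} and (\ref{conv}) give
$\|h_{i+1}(t)\|_{n,m}\le C\int_0^t(\|h_i\|_{n,m}+\nu)\,dt'$. By induction
$\|h_i(t)\|_{n,m}\le\nu(e^{Ct}-1)\le1$ for small $\nu$. In the same way
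$\|g_{i+1}-g_i\|_{n-2,m}\le C\int_0^t\|g_i-g_{i-1}\|_{n-2,m}\,dt'$.
Hence the $g_i$ converge to the required solution.
\end{proof}

From now on we use the scales
$$
R=\eps^{-\delta},\qquad \eta=\eps^{1/2520},\qquad
s_0=\eta^{42}=\eps^{1/60},\qquad s_1=\eta^{1/60},
$$
so that $1/\nu\le R$. We take $g$ from Lemma~\ref{reg} with $n=18$ and
$m\ge4+1/\delta$. Then
\begin{equation}\label{tail}
\sup_{t,x}\int_{|v|\ge R}g(t,x,v)\,dv\le C\eps .
\end{equation}

Constants $C$ may depend on $\phi,f,T,\delta$, but exponents denoted by $c$ are
absolute. For a random variable $\xi$ and a number $b$ we write $\xi\prec b$ if
$\|\xi\|_{L^q}\le C_qR^cb$ for all $q<\infty$, with $c$ independent of $q$ and $\delta$.
An event is called negligible if its probability is at most $C_qN^{-q}$ for every $q$.
The relation $\prec$ is preserved by products, and by maxima of polynomially many
variables with common constants. If $\xi\prec b$, then $|\xi|\le R^{c+1}b$ outside a
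negligible event. Only finitely many exponents $c$ occur below, and we choose $\delta$
so small that $R^c\le\eta^{-1/1000}$ for all of them. We may assume that $N$ is large.

Let $\zeta_R(v)=\zeta(v/R)$, where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=1$ for
$|v|\le3/2$ and $\zeta=0$ for $|v|\ge2$.

\begin{remark}\label{unif}\rm
Let $\cE_t$ be random distributions of order at most two supported in $\{|v|\le R\}$.
If $\sup_t|\langle\cE_t,\varphi\rangle|\prec b\|\varphi\|_3$ uniformly in
$\varphi\in C_b^\infty$, then $\sup_t\|\cE_t\|_{-10}\prec b$. Indeed, expand
$\zeta_R\varphi$ in a Fourier series on $\T\times[-3R,3R]^3$. The coefficient with index
$n\in\mathbb{Z}^6$ is at most $CR^{10}\langle n\rangle^{-10}\|\varphi\|_{10}$, and
$\sum_n\langle n\rangle^{-7}<\infty$. The same argument applies to
$\zeta_R(\mu_0-f_0)$ with $b=N^{-1/2}$. Since $f_0$ has moments of all orders, we get
$\|\mu_0-f_0\|_{-10}\prec\eps$.
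\end{remark}

Let $\tau$ be the first time $t\le T$ at which one of the following occurs, and let
$\tau=T$ if there is no such time:

\, (S1) \, $\max_i|V_i(t)|\ge R$;

\, (S2) \, $\|\mu_t-g(t)\|_{-12}\ge\eta$;

\, (S3) \, $|V_i(t)-V_i(t')|\ge s^{1/3}$ for some $i$, some $s\in\{s_0,s_1\}$ and some
$t'\in[(t-2s)_+,t]$.

\noindent
The event $\{\tau=0\}$ is negligible. We shall show that, outside a negligible event,
none of (S1)--(S3) holds at $t=\tau$.

\section{Estimates before the stopping time}

We switch off the force at time $\tau$. Thus the velocities are constant afterwards,
while the positions continue to move by the first equation in (\ref{sys}). We keep the
same notation for this process and denote its filtration by $(\cF_t)$. All random
variables estimated below are set to zero on $\{\tau=0\}$. On $\{\tau>0\}$ we have, for
all times,
\begin{equation}\label{mod}
|V_i(t)|\le R,\qquad |V_i(t)-V_i(t')|\le s^{1/3}\quad
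\hbox{if } |t-t'|\le2s,\ s\in\{s_0,s_1\}.
\end{equation}
The second inequality also holds on $\{\tau=0\}$.

\begin{lemma}\label{harn}
Let $s\in\{s_0,s_1\}$, $0\le t_0\le t\le t_0+2s$, $r\ge\eps^9$ and
$Y_j=X_j(t_0)+(t-t_0)V_j(t_0)$. For every set $S$ of $k$ indices and all $y_j\in\T$,
$$
\E\Bigl[\prod_{j\in S}P_r(X_j(t)-y_j)\Bigm|\cF_{t_0}\Bigr]
=e^{\vartheta}\prod_{j\in S}P_{r+\nu(t-t_0)}(Y_j-y_j),
\qquad |\vartheta|\le CkR^2s^{1/3}.
$$
\end{lemma}
\begin{proof}
For $t_0\le t'\le t$ let
$$
U(t')=\prod_{j\in S}P_{r+\nu(t-t')}\bigl(X_j(t')+(t-t')V_j(t_0)-y_j\bigr).
$$
Each factor solves the adjoint equation with the velocity frozen at $V_j(t_0)$, and the
noises are independent. So in It\^o's formula only the defects
$(V_j(t')-V_j(t_0))\cdot\nabla P$ remain. By (\ref{poi}) and (\ref{mod}), the drift of
$U$ is at most $2ks^{1/3}(r+\nu(t-t'))^{-1}U$ in absolute value. Gronwall's inequality
for $\E[U(t')|\cF_{t_0}]$ gives
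$|\vartheta|\le2ks^{1/3}\nu^{-1}\log(1+2\nu s/r)$.
\end{proof}

\begin{lemma}\label{dens}
Let $\Lambda=\sup_{t\le\tau+s_1}\|P_\eps\rho_t\|_{L^\infty}$. The event $\{\Lambda>R\}$
is negligible, and $\Lambda\prec1$.
\end{lemma}
\begin{proof}
Fix $t\le T+1$, $x$ and $k$, and let $t_0=(t-2s_1)_+$. We claim that
\begin{equation}\label{mom}
\E\bigl[(P_\eps\rho_t(x))^k;\ t_0<\tau\bigr]\le C_k .
\end{equation}
Expand the power. Since $P_\eps/N\le C$, repeated indices can be removed. By
Lemma~\ref{harn} it remains to bound $N^{-l}\sum\prod_{j\in S}\psi(Z_j(t_0))$, where the
sum is over the sets $S$ of size $l\le k$ and
$\psi(y,v)=P_{\eps+\nu(t-t_0)}(y+(t-t_0)v-x)$. If $t_0=0$, its expectation is at most
$\langle f_0,\psi\rangle^l\le C^l$ by independence. If $0<t_0<\tau$, it is at most
$\langle\mu_{t_0},\psi\rangle^l$. As (S2) fails at $t_0$,
$$
\langle\mu_{t_0},\psi\rangle\le\int\sup_yg(t_0,y,v)\,dv+C\eta(\nu s_1)^{-15}\le C .
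$$
This proves (\ref{mom}).

Let $\sigma$ be the first time at which $\|P_\eps\rho_t\|_{L^\infty}\ge R$, and let $t$
be the next point of the grid $\eps^5\mathbb{N}$. Suppose that $\tau>0$ and
$\sigma\le\tau+s_1$. With probability at least $1-CN\eps^4\ge1/2$ given $\cF_\sigma$, no
particle is displaced by more than $\eps/10$ between $\sigma$ and $t$. In that case, by
(\ref{poi}), $P_\eps\rho_t(x)\ge R/2$ at a point $x$ of a fixed spatial grid of mesh at
most $\eps/10$. Moreover, $(t-2s_1)_+<\tau$. There are polynomially many pairs $(t,x)$,
so (\ref{mom}) with large $k$ proves the first assertion. The second follows because
$\Lambda\le CN$ always.
\end{proof}

Put $\chi_{ij}=\chi(X_{ij},V_{ij})$ and
$$
\chi_i=\sum_{j\ne i}\chi_{ij},\qquad A_i=F_i\otimes\chi_i,\qquad
b_i=\sum_{j\ne i}\bigl((F_i-F_j)\cdot\nabla_w\bigr)\chi_{ij}.
$$
Lemmas~\ref{cor} and~\ref{dens} give
\begin{equation}\label{size}
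\mathcal{L}\chi_i=-F_i+b_i,\qquad
F_i\prec\eps^{-1/2},\quad\chi_i\prec\eps^{1/2},\quad A_i\prec1,\quad b_i\prec1 .
\end{equation}
These bounds hold for the suprema over $i$ and $t\le\tau+s_1$.

The next lemma identifies the collision operator. For $s\in\{s_0,s_1\}$ let
$$
\overline A_i^{\,s}=\frac1N\sum_jP_{2s^2}(X_{ij})\,a_\nu(V_{ij}),\qquad
\overline b_i^{\,s}=\frac2N\sum_jP_{2s^2}(X_{ij})\,{\rm div}\,a_\nu(V_{ij}).
$$

\begin{lemma}\label{repl}
Let $s\in\{s_0,s_1\}$ and let $H$ be a component of $A_i-\overline A_i^{\,s}$ or of
$b_i-\overline b_i^{\,s}$. Then, uniformly in functions $\psi$ with $\|\psi\|_1\le1$,
$$
\sup_{t\le\tau}\Bigl|\int_0^t\psi(Z_i)H\,dt'\Bigr|\prec s^{1/3}.
$$
\end{lemma}
\begin{proof}
The terms with $j=i$ are $\prec\eps^3s^{-6}\le s$, and we omit them. For $t\ge s$ set
$\xi_t=I_{\{t-s<\tau\}}\psi(Z_i(t))H(t)$. We have $\sup_{t\le\tau+s}|H|\prec1$, so up to
an error $\prec s$ it suffices to estimate $\int_s^t\xi_{t'}dt'$.
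Divide the time axis into intervals of length $s$. The integrals of
$\xi_t-\E[\xi_t|\cF_{t-s}]$ over the even intervals are martingale differences of size
$\prec s$, and the same is true for the odd intervals. By Burkholder's inequality they
contribute $\prec s^{1/2}$. It remains to prove that
\begin{equation}\label{cond}
\E[\xi_t|\cF_{t_0}]\prec s^{1/3},\qquad t_0=t-s .
\end{equation}

We work on $\{t_0<\tau\}$. Replace $\psi(Z_i(t))$ by $\psi(Z_i(t_0))$, and replace all
velocities in $H$ by their values at time $t_0$. By (\ref{chi}), (\ref{mod}) and the
bound $\E\min(1,|W_i(s)|^2)\le Cs$, this changes (\ref{cond}) by $\prec s^{1/3}$.

Now $H$ is a sum of $O(N^2)$ terms $h$. Each of them is a function of two or three
positions with Lipschitz constant $\prec\eps^{-1}$. Convolving every term with $P_r$,
$r=\eps^9$, in each variable changes $H$ by $\prec\eps$. By Lemma~\ref{harn}, the
conditional expectation of a convolved term is
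\begin{equation}\label{prod}
\int h\prod\pi_j+O(R^2s^{1/3})\int|h|\prod\pi_j,
\qquad \pi_j=P_{r+\nu s}(\,\cdot-Y_j).
\end{equation}
Since $|Y_j-X_j(t_0)|\le Rs$, by (\ref{poi}) and Lemma~\ref{dens} we have
$\|N^{-1}\sum_j\pi_j\|_{L^\infty}\prec1$. Together with (\ref{chi}) this shows that the
sum of all integrals $\int|h|\prod\pi_j$ is $\prec1$. So only the first integrals in
(\ref{prod}) have to be computed.

A term with three distinct indices $i,j,l$ is a product of $\chi_{ij}$ or
$\nabla_w\chi_{ij}$ with $F(X_{il})$ or $F(X_{jl})$. We integrate in $x_l$ first. By
(\ref{PF}), $\|\sum_l|F*\pi_l|\|_{L^\infty}\prec\eps^{1/2}/s$. The remaining integrals,
summed over $j$, are $\prec\eps^{1/2}$. Thus these terms contribute $\prec\eps/s$.

The other terms of $A_i$ and $b_i$ are $F(X_{ij})\otimes\chi_{ij}$ and
$2(F(X_{ij})\cdot\nabla_w)\chi_{ij}$. Under $\pi_i\otimes\pi_j$ the difference of the
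positions has density $\Pi_j=P_{2r+2\nu s}(\,\cdot-Y_i+Y_j)$, and
$N^{-1}\sum_j\Pi_j(0)\prec1$. On the support of $F$ we have
$\Pi_j=\Pi_j(0)(1+O(R\eps/s))$. By (\ref{chi}) and (\ref{GK}), up to an error
$\prec\eps/s$ these terms give
$$
\frac1N\sum_{j\ne i}\Pi_j(0)\,a_\nu(V_{ij}(t_0))
\qquad\hbox{and}\qquad
\frac2N\sum_{j\ne i}\Pi_j(0)\,{\rm div}\,a_\nu(V_{ij}(t_0)).
$$
By (\ref{poi}), $\int P_{2s^2}\Pi_j=\Pi_j(0)(1+O(Rs))$. Hence $\overline A_i^{\,s}$ and
$\overline b_i^{\,s}$ give the same sums up to an error $\prec s$. This proves
(\ref{cond}).
\end{proof}

\begin{lemma}\label{vel}
Outside a negligible event neither {\rm(S1)} nor {\rm(S3)} holds at time $\tau$.
\end{lemma}
\begin{proof}
All integrals below are stopped at $\tau$. By (\ref{size}) we have
$d\chi_i=(b_i-F_i)\,dt+dM$ with a martingale $M$. Hence
\begin{equation}\label{Vchi}
d(V_i+\chi_i)=b_i\,dt+dM .
\end{equation}
We estimate $M$ by means of the square of the corrector. Let $[M]_I$ be the increment
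of the quadratic variation over an interval $I=[t_0,t]\subset[0,T]$. It\^o's formula
gives
$$
[M]_I=|\chi_i(t\wedge\tau)|^2-|\chi_i(t_0\wedge\tau)|^2+2\int_I{\rm tr}\,A_i\,dt'
-2\int_I\chi_i\cdot b_i\,dt'-2\int_I\chi_i(t'-)\cdot dM .
$$
By the Burkholder--Davis--Gundy inequality, the last integral has $L^q$-norm at most
$C_q\|\sup|\chi_i|\|_{L^{2q}}\|[M]_I\|_{L^q}^{1/2}$. Therefore,
\begin{equation}\label{br}
\|[M]_I\|_{L^q}\le4\Bigl\|\int_I{\rm tr}\,A_i\,dt'\Bigr\|_{L^q}+C_qR^c\eps^{1/2}.
\end{equation}
Let $|I|\le4s$ with $s\in\{s_0,s_1\}$. By (\ref{size}), (\ref{Vchi}) and (\ref{br}), the
oscillation of $V_i$ on $I$ is $\prec s^{1/2}$. Outside a negligible event it is less
than $s^{1/3}$ for all $i$ and all intervals $[2ns,(2n+4)s]\cap[0,T]$. This excludes
(S3).

For (S1) we need a bound without powers of $R$. The entries of $\overline A_i^{\,s_1}$
and $\overline b_i^{\,s_1}$ have the form $\langle\mu_t,\Psi\rangle$, where
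$\|\Psi\|_{12}\le CR^cs_1^{-30}=CR^c\eta^{-1/2}$. Also
$|\langle g(t),\Psi\rangle|\le C$ by (\ref{conv}). For $t<\tau$ condition (S2) fails, so
these entries are bounded by $C$. By Lemma~\ref{repl} with $s=s_1$ and $\psi=1$, the
suprema of the time integrals of $A_i$ and $b_i$ have $L^q$-norms at most $C_q$.
Now (\ref{Vchi}) and (\ref{br}) yield $\|\sup_{t\le\tau}|V_i(t)|\|_{L^q}\le C_q$.
Hence (S1) has probability at most $C_qNR^{-q}$ for every $q$.
\end{proof}

Set $\ell=s_0^2=\eta^{84}$ and $u_t=P_\ell\mu_t$. For every $x$ this is a measure in $v$
of mass at most $\Lambda$. Define distributions $J_t$, $\cE_t$, $\cE'_t$ for $t\le\tau$
by
$$
\langle J_t,\varphi\rangle=\frac1N\sum_i
\bigl(A_i:\nabla_v^2\varphi(Z_i)+b_i\cdot\nabla_v\varphi(Z_i)\bigr),
$$
\begin{equation}\label{appr}
\mu_t=\mu_0+\int_0^t(L_0^*\mu+J)\,dt'+\cE_t,\qquad
u_t=u_0+\int_0^t\bigl(L_0^*u+Q_\nu(u,u)\bigr)\,dt'+\cE'_t .
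\end{equation}
They are supported in $\{|v|\le R\}$.

\begin{lemma}\label{err}
We have $\sup_{t\le\tau}\|\cE_t\|_{-10}\prec\eps^{1/2}$ and
$\sup_{t\le\tau}\|\cE'_t\|_{-10}\prec\eta^{14}$.
\end{lemma}
\begin{proof}
By Remark~\ref{unif} it suffices to consider a fixed $\varphi$ with $\|\varphi\|_3\le1$.
Let
$$
\Phi=\frac1N\sum_i\bigl(\varphi(Z_i)+\chi_i\cdot\nabla_v\varphi(Z_i)\bigr).
$$
Then $\Phi-\langle\mu,\varphi\rangle\prec\eps^{1/2}$. By (\ref{size}) the terms
$F_i\cdot\nabla_v\varphi$ cancel in $\mathcal{L}\Phi$, and
$$
\mathcal{L}\Phi=\langle\mu,L_0\varphi\rangle+\langle J,\varphi\rangle
+\frac1N\sum_i\Bigl(\chi_i\cdot L_0\nabla_v\varphi(Z_i)
+\frac{\nu}{\pi^2}\int\Delta_y\chi_i\cdot\Delta_y\nabla_v\varphi(Z_i)\,
\frac{dy}{|y|^4}\Bigr),
$$
where $\Delta_y$ is the increment when $X_i$ is moved by $y$. By (\ref{chi}),
$|\Delta_y\chi_i|\le CR^c\Lambda\eps^{1/2}\min(1,|y|/\eps)$. Since
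$\int\min(1,|y|/\eps)\min(1,|y|)|y|^{-4}dy\le C\log(1/\eps)$, the last sum is
$\prec\eps^{1/2}$. In the same way, moving any one particle by $y$ changes $\Phi$ by at
most
$$
CR^c\Lambda N^{-1}\bigl(\min(1,|y|)+\eps^{1/2}\min(1,|y|/\eps)\bigr).
$$
So the martingale part of $\Phi$ has jumps $\prec N^{-1}$ and predictable quadratic
variation $\prec N^{-1}$. By the Burkholder--Rosenthal inequality its supremum is
$\prec N^{-1/2}$. This proves the first bound.

The convolution $P_\ell$ commutes with $L_0^*$, so
$\cE'_t=P_\ell\cE_t+\int_0^t(P_\ell J-Q_\nu(u,u))\,dt'$. By (\ref{poi}),
$\langle P_\ell J-J,\varphi\rangle\prec\ell$. Furthermore,
$$
\langle Q_\nu(u,u),\varphi\rangle
=\frac1N\sum_i\int_\T P_\ell(x-X_i)\,(D_u\varphi)(x,V_i)\,dx .
$$
Here we may evaluate the derivatives of $\varphi$ at $X_i$ instead of $x$, with an error
$\prec\ell$. Since $P_\ell*P_\ell=P_{2\ell}$, the result is $\langle J,\varphi\rangle$
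with $A_i,b_i$ replaced by $\overline A_i^{\,s_0},\overline b_i^{\,s_0}$.
It remains to apply Lemma~\ref{repl} and to note that $s_0^{1/3}=\eta^{14}$.
\end{proof}

\section{Stability of approximate solutions}

This section is deterministic. We discard a negligible event, so that $\tau>0$,
$\Lambda\le R$, and the bounds in (\ref{size}), Remark~\ref{unif} and Lemma~\ref{err}
hold pathwise. From now on $\xi\prec b$ means $|\xi|\le CR^cb$, and $t\le\tau$.

Let $d=u-g$. A jump of one particle changes $\mu_t$ by at most $2/N$ in total variation,
and $\|\mu_t-u_t\|_{-1}\prec\ell$. Hence the definition of $\tau$ gives
\begin{equation}\label{weak}
\|d_t\|_{-12}\le2\eta .
\end{equation}
The term $Q_\nu(d,d)$ contains a product at the same point $x$, so it cannot be
estimated in this norm. We first pass to norms with no negative derivatives in $x$.
Let $H^{j}$ be the $L^2$-Sobolev spaces in $v$, let $\cH^{-j}=L^2(\T;H^{-j})$, and put
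$S_j=\sup_{t\le\tau}\|d_t\|_{\cH^{-j}}$. Finite measures belong to $H^{-2}$, so
$S_j\prec1$ for $j\ge2$.

Since $u$ is supported in $\{|v|\le R\}$, we have $d=\zeta_Rd-(1-\zeta_R)g$. By
(\ref{tail}), for every $x$ and every function $\Psi$ of $v$,
\begin{equation}\label{loc}
|\langle d(x),\Psi\rangle|\prec\bigl(\|d(x)\|_{H^{-j}}+\eps\bigr)\|\Psi\|_j .
\end{equation}
Taking for $\Psi$ the translates of the derivatives of $a_\nu$, we obtain
\begin{equation}\label{ad}
\|a_\nu*d(x)\|_{j'}\prec\|d(x)\|_{H^{-j}}+\eps
\end{equation}
for any fixed $j$ and $j'$. For fixed $x$, the weak form of $Q_\nu$ shows that
$$
\|Q_\nu(h,h')\|_{H^{-j-2}}\le C\|a_\nu*h\|_{j+1}\|h'\|_{H^{-j}} .
$$
Writing $Q_\nu(u,u)-Q_\nu(g,g)=Q_\nu(u,d)+Q_\nu(d,g)$, we conclude that for $j\ge2$
\begin{equation}\label{bil}
\|Q_\nu(u,u)-Q_\nu(g,g)\|_{\cH^{-j-2}}\prec S_j+\eps .
\end{equation}

\begin{lemma}\label{strong}
For every fixed $m\ge1$ we have $S_{14+2m}\prec\eta^{m/(m+14)}$.
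\end{lemma}
\begin{proof}
The exponent $c$ here depends on $m$, but only two values of $m$ will be used.
Expand in Fourier series in $x$, with frequencies $k\in2\pi\mathbb{Z}^3$. The semigroup
$U(t)$ generated by $L_0^*$ multiplies the $k$th coefficient by
$e^{-t(\nu|k|+ik\cdot v)}$. The norm of this multiplier in $H^{-j}$ is at most
$$
C\langle tk\rangle^je^{-\nu t|k|}\le CR^je^{-\nu t|k|/2}.
$$
Consider the three kinds of terms in Duhamel's formula.

A source bounded by $b$ in $\cH^{-j}$ contributes $\prec b/K$ on the frequencies
$|k|>K$.

An error $\cE$ supported in $\{|v|\le R\}$ contributes
$\cE_t+\int_0^tU(t-t')L_0^*\cE_{t'}\,dt'$. Since $H^{12}\subset C_b^{10}$, the $k$th
coefficient of this expression has $H^{-12}$-norm
$\prec\langle k\rangle^{11}\sup_t\|\cE_t\|_{-10}$.

The initial value is $d_0=P_\ell(\mu_0-f_0)+(P_\ell f_0-f_0)$. Its $\cH^{-12}$-norm is
$\prec\ell^{-13}\eps+\ell$, so it contributes $\prec\eta$.

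Let $j\ge14$ and $1\le K\le1/\eta$. We estimate $d$ in $\cH^{-j-2}$ in three ranges.

For $|k|>1/\eta$ we apply $P_\ell$ to the first equation in (\ref{appr}) and subtract
the equation for $g$. The source $P_\ell J-Q_\nu(g,g)$ is $\prec1$ in $\cH^{-4}$ by
(\ref{size}). The coefficients of the error $P_\ell\cE$ carry the factor $e^{-\ell|k|}$.
So this range contributes $\prec\eta+\ell^{-13}\eps^{1/2}\prec\eta$.

For $K<|k|\le1/\eta$ we use the second equation in (\ref{appr}) and (\ref{bil}). This
range contributes $\prec\eta+K^{-1}(S_j+\eps)+\eta^{-13}\eta^{14}$.

For $|k|\le K$ we use (\ref{weak}) and $H^{14}\subset C_b^{12}$. This range contributes
$\prec K^{14}\eta$.

Thus $S_{j+2}\prec K^{14}\eta+K^{-1}S_j$. Starting from $S_{14}\prec1$, we obtain
$S_{14+2m}\prec K^{14}\eta+K^{-m}$. Take $K=\eta^{-1/(m+14)}$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
Lemma~\ref{strong} with $m=14$ and $m=266$ gives $S_{42}\prec\eta^{1/2}$ and
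$S_{546}\prec\eta^{19/20}$. By interpolation,
$S_{10}\le S_2^{4/5}S_{42}^{1/5}\prec\eta^{1/10}$. Let $\|\varphi\|_{12}\le1$. Apply
(\ref{loc}) with $j=10$ to $\Psi=D_d\varphi$, and apply (\ref{ad}) with $j=546$ to the
coefficients of $D_d$. The Cauchy inequality in $x$ yields
\begin{equation}\label{quad}
|\langle Q_\nu(d,d),\varphi\rangle|\prec(S_{10}+\eps)(S_{546}+\eps)\prec\eta^{21/20}.
\end{equation}

Fix $t\le\tau$ and $\psi\in C_b^\infty$ with $\|\psi\|_{12}\le1$. Let $\varphi$ solve the
approximating adjoint equation
$$
\partial_{t'}\varphi+L_0\varphi+D_g\varphi=0\quad\hbox{on }(0,t),\qquad\varphi(t)=\psi .
$$
By Lemma~\ref{ole} and (\ref{conv}), $\|\varphi(t')\|_{12}\le C$ with a constant
independent of $\nu$. The equation then gives
$\|\zeta_R\partial_{t'}\varphi\|_{10}\le CR$. We have
$$
Q_\nu(u,u)-Q_\nu(g,g)=Q_\nu(g,d)+Q_\nu(d,g)+Q_\nu(d,d).
$$
When the equation for $d$ is tested against $\varphi$, the first of these terms cancels:
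$$
\langle d_t,\psi\rangle=\langle d_0,\varphi(0)\rangle
+\int_0^t\langle Q_\nu(d,g)+Q_\nu(d,d),\varphi\rangle\,dt'
+\langle\cE'_t,\psi\rangle-\int_0^t\langle\cE',\partial_{t'}\varphi\rangle\,dt' .
$$
The terms containing $d_0$ and $\cE'$ are $\prec\eta^{14}$. By (\ref{conv}), again
uniformly in $\nu$,
$$
|\langle Q_\nu(d,g),\varphi\rangle|
=\Bigl|\Bigl\langle d,\ \sum_{\alpha,\beta}a_\nu^{\alpha\beta}*
(\varphi\,\partial_{v_\alpha}\partial_{v_\beta}g)
+\kappa\,p_{2\nu}*(\varphi g)\Bigr\rangle\Bigr|\le C\|d\|_{-12}.
$$
Using (\ref{quad}) and taking the supremum over $\psi$, we arrive at
$$
\|d_t\|_{-12}\le C\int_0^t\|d_{t'}\|_{-12}\,dt'+CR^c\eta^{21/20}.
$$
The constant in front of the integral contains no power of $R$. Hence Gronwall's
inequality gives $\|\mu_t-g(t)\|_{-12}\prec\eta^{21/20}$ for $t\le\tau$, and (S2) does not
hold at $\tau$ for large $N$.

By Lemma~\ref{vel}, outside a negligible event none of (S1)--(S3) holds at $\tau$.
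By right continuity this means that $\tau=T$. So the force has not been switched off
before $T$, and the solution of (\ref{sys}) satisfies $\|\mu_t-g(t)\|_{-12}\le\eta$ on
$[0,T]$. Mollifying Lipschitz test functions on the scale $\eta^{1/12}$, we obtain
$\|\mu_t-g(t)\|_{-1}\le C\eta^{1/12}\le C\nu$. Finally,
$\|g(t)-f(t)\|_{L^1}\le C\nu$ by Lemma~\ref{reg}.
\end{proof}

\begin{remark}\rm
The theorem does not settle the Hamiltonian case $\nu=0$. In our regime the noise
displaces a particle by the range of the potential in the time $\eps/\nu$. This is much
longer than one encounter, but much shorter than the kinetic time. The exponent $\delta$
given by the proof is very small, and we have not tried to optimize it. The choice of
the Cauchy process also matters. It damps a spatial frequency $k$ at the rate $\nu|k|$,
which is comparable with transport on every scale, up to powers of $\nu$. This was used
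in Lemmas~\ref{harn} and~\ref{strong}. The proof does not cover Brownian noise in the
positions or in the velocities.
\end{remark}

\end{document}
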